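# The planar Calderón problem for bounded measurable conductivities: local data and the $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded measurable conductivity in a simply connected planar Lipschitz domain is determined by its Dirichlet-to-Neumann map on an arbitrarily small boundary arc. On simply connected $C^{1,\alpha}$ domains the same holds for $\operatorname{div}(\sigma|\nabla u|^{p-2}\nabla u)=0$, for every $1<p<\infty$. With data on the whole boundary, uniqueness holds for every $p$ on every bounded open set.

## 1. Introduction

Fix $1<p<\infty$, and put $q=p/(p-1)$ and $A(\xi)=|\xi|^{p-2}\xi$. A *conductivity* is a measurable function bounded above and below by positive constants. For bounded open $\Omega\subset\mathbb R^2$ and $f\in W^{1,p}(\Omega)$, let $u_f\in f+W^{1,p}_0(\Omega)$ solve $\operatorname{div}(\sigma A(\nabla u_f))=0$. The Dirichlet-to-Neumann map is
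$$\langle\Lambda_\sigma f,h\rangle=\int_\Omega\sigma A(\nabla u_f)\cdot\nabla h .$$

**Theorem 1 (local data).** *Let $\Omega\subset\mathbb R^2$ be a bounded simply connected domain of class $C^{1,\alpha}$, $\alpha>0$. If $p=2$, a Lipschitz boundary suffices. Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. If two conductivities satisfy $\langle\Lambda_{\sigma_1}f,h\rangle=\langle\Lambda_{\sigma_2}f,h\rangle$ for all $f,h$ with traces supported in $\Gamma$, then $\sigma_1=\sigma_2$ a.e.*

**Theorem 2 (full data).** *Let $\Omega\subset\mathbb R^2$ be any bounded open set. If two conductivities satisfy $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\sigma_1=\sigma_2$ a.e.*

### Previous results

For $p=2$, Theorem 2 is the theorem of Astala and Päivärinta [AP]. Uniqueness from one arc was proved for smooth conductivities by Imanuvilov, Uhlmann and Yamamoto [IUY], and on surfaces by Guillarmou and Tzou [GT]. The weakest general regularity assumption I know is $\sigma\in W^{3,r}$, $r>2$ [IY]. These results also allow multiply connected domains, which Theorem 1 does not.

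For measurable $\sigma$, Astala, Lassas and Päivärinta [ALP, Theorem 2.3] need both the local Dirichlet-to-Neumann and the local Neumann-to-Dirichlet map. This requires imposing two different conditions on the inaccessible boundary.

For $p\ne2$, the problem was introduced by Salo and Zhong [SZ], who determined the boundary values of $\sigma$. Later work recovered the convex hull of an inclusion [BKS, BHKS] and gave planar uniqueness for Lipschitz conductivities with $\sigma_1\ge\sigma_2$ [GKS]. Cârstea and Feizmohammadi [CF] proved planar uniqueness for $C^\infty$ conductivities with full data. A recent preprint [X] treats smooth conductivities in dimension at least three.

To my knowledge, Theorem 1 is new for every $p$, including $p=2$, and Theorem 2 is new for every $p\neq2$. In particular, an arbitrary measurable inclusion is determined, rather than only its convex hull. The proof does not use the theorem of [AP].

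### Method

The proof in [CF] linearizes at a solution whose gradient is bounded above and below. Such bounds are unavailable for measurable $\sigma$.

Our method resembles the approach of Nikolić and Kaltenbacher [NK] to an interface problem with $p$-Laplace damping, which builds on [IKP] and the Murat–Simon method of mappings. They never differentiate the state. They pull it back to a fixed configuration and use continuity estimates that come from monotonicity. Here the unknown is reversed: we prescribe the pulled-back state $F$ and solve for the mapping $\varphi$.

We choose $F$ nearly affine near a focal point and rapidly oscillating elsewhere. For $p=2$ it is $\int\exp(Q^N)\,dw$, with $Q$ a quadratic polynomial. Continuity of the state then gives mappings for $\sigma_1$ and $\sigma_2$ that agree outside the body. The oscillation makes both mappings conformal away from the focus, so in the limit they agree right up to it. This determines the conductivity there.

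Borrowed ideas include the factorization of oscillating solutions through homeomorphisms [AP], localization by nonlinear phases [Bu], Wolff's exponential solutions [W], and reflection [ALP, Is].

## 2. Reduction and tools

Identify $\mathbb R^2$ with $\mathbb C$. Write $\nabla f=f_x+if_y$, $a\wedge b=\operatorname{Im}(\bar ab)$, $B_r=B(0,r)$ and $B=B_1$. The average of $f$ over $R$ is $(f)_R$. The Cauchy and Beurling transforms are $\mathcal C$ and $S$. Recall that $S$ is an isometry of $L^2$, maps $L^\infty$ to BMO, and satisfies $\bar\partial S=\partial$. Also, $S1_\Delta=0$ in $\Delta$ for every disc $\Delta$.

A *$\sigma$-pair* is a map $H=u+iv$ with $u\in W^{1,p}_{loc}$, $v\in W^{1,q}_{loc}$ and
$$\nabla v=i\sigma A(\nabla u).$$
Let $\tau$ be either $z\mapsto\bar z$ or $z\mapsto-\bar z$. A map $H$ is *symmetric* if $H\circ\tau=\tau\circ H$.

**Theorem 3.** *Let $\sigma_1,\sigma_2$ be $\tau$-invariant conductivities on $B$. Suppose that for every symmetric $\sigma_1$-pair $H$ on $B$ there is a $\sigma_2$-pair $TH$ on $B$ with $TH=H$ on $B\setminus B_{1/4}$. Then $\sigma_1=\sigma_2$ a.e. in $B_{1/4}$.*

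**Theorem 3 implies Theorems 1 and 2.** Take $\tau z=-\bar z$. We first arrange that $\Omega\subset B_{1/5}\cap\{\operatorname{Re}z>0\}$ and
$$\langle\Lambda_{\sigma_1}f,h\rangle=\langle\Lambda_{\sigma_2}f,h\rangle\quad\text{for all smooth }\tau\text{-odd }f,h.\tag{1}$$
In Theorem 2 a similarity achieves this.

In Theorem 1, choose a smooth convex domain $\Omega'$ in that half-disc whose boundary contains an open segment $I$ of the imaginary axis. Choose a conformal map $m:\Omega'\to\Omega$ with $\partial\Omega\setminus\Gamma\subset m(I)$. Pulling back replaces $\sigma_j$ by $|m'|^{2-p}\sigma_j\circ m$. This is a conductivity, trivially if $p=2$ and by the Kellogg–Warschawski theorem otherwise. Odd functions vanish on $I$, so (1) holds on $\Omega'$.

By density, (1) extends to odd $W^{1,p}$ functions. Extend $\sigma_j$ evenly to $\tau\Omega$, and by $1$ elsewhere. Let $u+iv$ be a symmetric $\sigma_1$-pair, so that $u$ is odd. Obtain $\tilde u$ by replacing $u$ in $\Omega$ and $\tau\Omega$ by the $\sigma_2$-solutions with the same boundary values.

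The field $\sigma_2A(\nabla\tilde u)-\sigma_1A(\nabla u)$ vanishes off $\Omega\cup\tau\Omega$. It annihilates gradients of odd test functions by (1), and gradients of even ones by parity. It therefore equals $-i\nabla v_0$ for some $v_0\in W^{1,q}$ vanishing off $B_{1/5}$. Set $TH=\tilde u+i(v+v_0)$. ∎

The substitution $H\mapsto-iH(iz)$ exchanges $p$ with $q$, replaces $\sigma$ by $\sigma(iz)^{1-q}$, and exchanges the two reflections. So in proving Theorem 3 **we assume $p\ge2$**. All conductivities below have common upper and lower bounds.

We use the following standard facts.

**(T1)** The components of a pair solve weighted $p$- and $q$-Laplace equations. They satisfy the comparison principle, Caccioppoli's inequality and local Hölder estimates [HKM].

Suppose $\sigma_n\to\sigma$ locally in measure and $u_n+iv_n$ are locally uniformly bounded $\sigma_n$-pairs. Then a subsequence converges locally uniformly to a $\sigma$-pair $u+iv$, and the gradients converge in $L^p_{loc}\times L^q_{loc}$. For the gradients, test with $\zeta(u_n-u)$, where $\zeta$ is a cutoff, and use $(A(\xi)-A(\xi'))\cdot(\xi-\xi')\ge c|\xi-\xi'|^p$. In particular, $TH$ is unique and $T$ is continuous for locally uniform convergence.

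**(T2)** Quasiregular maps with common distortion and $L^2$ bounds are locally bounded and equicontinuous. An entire quasiregular map of growth $O(\log|z|)$ is constant.

A *principal map* is an $f\in W^{1,2}_{loc}(\mathbb C)$ with $|f_{\bar z}|\le k1_B|f_z|$ for some $k<1$ and $f=z+O(1/z)$. It is a quasiconformal homeomorphism with $f(\bar B)\subset\bar B_2$ and $|f-z|\le3$. For fixed $k$, these maps form a compact family. See [AIM].

**(T3)** A continuous injective planar map is open, so it maps a disc into the convex hull of the image of its boundary. Suppose such maps converge locally uniformly. If the limit is injective, the inverses converge locally uniformly on its image. If the limit is holomorphic and nonconstant, it is injective. Both statements follow from degree theory.

**Lemma 1.** *Let $f_n$ be continuous and bounded in $W^{1,q}(O)$, with $f_n\to f$ in $L^1(O)$.*

*(a) If $B(x,r)\subset O$, every subset of $(0,r)$ of positive measure contains an $s$ such that a subsequence converges uniformly to $f$ on $\partial B(x,s)$.*

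*(b) If the $f_n$ are injective, then*
$$\lim_{r\to0}\limsup_n\sup_{B(x,r)}|f_n-f(x)|=0\quad\text{for a.e. }x,$$
*and $f_n\to f$ locally uniformly on every open set where $f$ is continuous.*

*Proof.* (a) Pass to a subsequence converging in $L^1$ on almost every circle. By Fatou's lemma, on almost every circle a further subsequence is bounded in $W^{1,q}$. This space embeds compactly into the continuous functions on the circle.

(b) Let $x$ be a Lebesgue point of $f$ and $|Df|$, or a point near which $f$ is continuous. Given $\epsilon>0$, there is an $r$ such that $\sup_{\partial B(x,s)}|f-f(x)|<\epsilon$ for a set of $s\in(r,2r)$ of positive measure. Apply (a) and (T3) to an arbitrary subsequence. ∎

**Lemma 2.** *Let $f_N$ be bounded in $L^q$ and supported in $B_4$. Suppose that for each $\epsilon>0$ and all large $N$, every point of $\{f_N\ne0\}$ outside a set of measure at most $\epsilon$ lies in a dyadic square $R$ with $\operatorname{diam}R<\epsilon$ and $|(f_N)_R|<\epsilon$. Then $f_N\rightharpoonup0$.*

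*Proof.* The maximal such squares are disjoint. For a Lipschitz test function $\zeta$, they contribute $O(\epsilon)$ to $\int\zeta f_N$. The remaining set contributes $O(\epsilon^{1/p})$. ∎

## 3. Reference states

Write $g=\frac q2\theta+i\rho$ with $\theta,\rho$ real, and put
$$E(g)=i\beta e^{2i\theta},\qquad\beta=\frac{p-2}{4(p-1)}.$$
The function $E$ is bounded, depends only on $\operatorname{Re}g$, and has Lipschitz constant $\kappa=(p-2)/p<1$.

A *phase*, on a disc or on $\mathbb C$, is a $W^{1,2}_{loc}$ solution of
$$\bar\partial g=\partial\big(E(g)\big).\tag{2}$$
Since $|g_{\bar z}|\le\frac\kappa2(|g_z|+|g_{\bar z}|)$, phases are uniformly quasiregular, and hence continuous.

Multiply (2) by $e^{-i\theta}$ and take real and imaginary parts. This gives
$$\operatorname{Im}\big(e^{i\theta}(\rho_z+i\theta_z)\big)=0,\qquad\operatorname{Re}\big(e^{i\theta}((p-1)\rho_z+i\theta_z)\big)=0.$$
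So (2) says exactly that there is a map $F_g=U+iV$, unique up to a constant, with
$$\nabla U=e^{\rho+i\theta},\qquad\nabla V=ie^{(p-1)\rho+i\theta}.$$
This *reference state* is a $1$-pair and a $C^1$ local diffeomorphism.

If $g$ is a phase, so are $g(kz+z_0)-\frac q2\arg k$ for $k\ne0$, and $g+c$ for $c\in\mathcal L:=\pi q\mathbb Z+i\mathbb R$.

Let $G$ be the inverse of the bi-Lipschitz map $\zeta\mapsto\zeta-E(\zeta)$. It commutes with translations by $\mathcal L$. Thus $G-z=E(G)$ is a periodic function of $\operatorname{Re}z$ alone, and it follows that $G$ is a phase. Its reference state is Wolff's solution $\Pi\circ G$, where
$$\Pi(g)=e^\rho\sin\theta+\tfrac i{p-1}e^{(p-1)\rho}\cos\theta.$$
The map $\Pi:\mathbb C\to\mathbb C\setminus\{0\}$ is a covering.

**Lemma 3.** *An entire phase with $\operatorname{Im}g\le C(1+|z|)$ is either constant or equal to $G(kz+z_0)-\frac q2\arg k$ for some $k\neq0$.*

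*Proof.* Let $h=S(E(g))\in\mathrm{BMO}$. Then $\|h\|_{L^2(B(z,1))}=O(\log|z|)$, and $g-h$ is entire. By the mean value property, $\operatorname{Im}(g-h)\le C(1+|z|)$, so $g-h=kz+\text{const}$. Applying (T2) to $g-kz_1$ on $B(z_1,1)$ gives
$$g(z)=kz+O(\log|z|).$$
If $k=0$, then $g$ is constant. Otherwise use the symmetry above to normalize $k=1$. Then $g$ is proper of degree one, hence quasiconformal.

By (2), both $g^{-1}$ and $G^{-1}$ solve the real-linear equation
$$-\omega_{\bar\zeta}=\tfrac12E'(\zeta)\big(\overline{\omega_\zeta}-\overline{\omega_{\bar\zeta}}\big),$$
where $E'$ is the derivative in $\operatorname{Re}\zeta$. Their difference is quasiregular and $O(\log|\zeta|)$, so it is constant. ∎

**Lemma 4.** *Let $\varphi:\mathbb C\to\mathbb C$ be continuous and injective, with $|\varphi|\le C(1+|z|)$. If $H=\Pi\circ G\circ\varphi$ is a $c$-pair for a constant $c>0$, then $\varphi=kz+O(1)$ for some $k\in\mathbb C$.*

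*Proof.* The function $u=\operatorname{Re}H$ is $p$-harmonic, so $\overline{\nabla u}$ is quasiregular [BI]. Any zero of $\nabla u$ is therefore isolated, with index $-m\le-1$. Away from the zeros, $DH$ is a positive diagonal matrix times the rotation by $-\arg\nabla u$. The image under $H$ of a small circle about a zero would thus have turning number $1+m\geq2$. This is impossible, because $H$ is locally injective and the image is a simple curve.

Hence $\nabla u=e^{\rho+i\theta}$ defines an entire phase. Since $|u|\le e^{C(1+|z|)}$, the interior gradient estimate gives $\rho\le C(1+|z|)$. Lemma 3 applies. Because $H$ omits $0$, the phase is nonconstant and
$$H=L\,\Pi(G(kz+z_0)),$$
with $L$ a positive diagonal matrix and no additive constant.

The map $L$ is isotopic to the identity on $\mathbb C\setminus\{0\}$ and commutes with diagonal scalings. Its lift through $\Pi$ therefore commutes with translations by $\mathcal L$, and so has bounded displacement. Thus $G\circ\varphi-G(kz+z_0)$ is bounded. ∎

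### Focusing

Fix a common Lebesgue point $x_0\in B_{1/4}$ of $\sigma_1,\sigma_2$ with $x_1:=\tau x_0\ne x_0$. It suffices to prove $\sigma_1(x_0)=\sigma_2(x_0)$. Put $d=|x_0-x_1|$ and, for small $\delta>0$,
$$Q(w)=\frac{(w-x_0)(w-x_1)}{\delta d},\qquad P_N=iQ^N,\qquad D=\{|Q|\le1\}.$$
The set $D$ consists of two closed Jordan regions $D_0,D_1$ with
$$B(x_i,\delta-C\delta^2)\subset D_i\subset B(x_i,\delta+C\delta^2).$$
Let $D^*$ be the union of $D$ and the critical point of $Q$.

For $t\in[0,1]$, the contraction principle gives a unique $g_{N,t}\in L^2(B_4)$ with
$$g_{N,t}=tP_N+S\big(1_{B_4}E(g_{N,t})\big).\tag{3}$$
It satisfies (2) in distributions. For a cutoff $\zeta$ and a difference quotient $\Delta_h$,
$$\zeta\Delta_hg=S(\zeta\Delta_hE(g))+\mathcal C\big(\Delta_hg\,\bar\partial\zeta-\Delta_hE(g)\,\partial\zeta\big).$$
The last term is bounded in $L^2_{loc}$, and the first is absorbed because $\kappa<1$. So $g_{N,t}$ is a phase.

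It depends continuously on $t$ in $L^2$, hence locally uniformly, and $g_{N,0}=0$. Uniqueness gives $g_{N,t}\circ\tau=-\overline{g_{N,t}}$. The reference state normalized by $F(0)=0$ is therefore symmetric. Write $g_N=g_{N,1}$.

**Lemma 5.** *(a) Fix $\delta$. Let $w_N$ lie in a compact subset of $B_4\setminus D^*$, and put $\ell_N=1/|P_N'(w_N)|$. Every sequence $N\to\infty$ has a subsequence along which, for suitable $c_N\in\mathcal L$,*
$$g_N(w_N+\ell_Nz)-c_N\to G(kz+z_0)-\tfrac q2\arg k$$
*locally uniformly, where $k=\lim\ell_NP_N'(w_N)$.*

*(b) $\limsup_{N}\|g_N\|_{L^2(D_0)}\le C\delta^{3/2}$, with $C$ independent of $\delta$.*

*Proof.* (a) Since $\ell_N\to0$ exponentially, $P_N(w_N+\ell_Nz)-P_N(w_N)\to kz$ along a subsequence, with $|k|=1$. By (3), $g_N-P_N$ is bounded in BMO. Choose $c_N$ so that the rescaled phases have bounded averages on $B$. By (T2), a subsequence converges to an entire phase of the form $kz+O(\log|z|)$. Apply Lemma 3.

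(b) Let $m_0$ be the mean of the periodic function $E\circ G$, and put $e_N=\overline{P_N'}/P_N'$. In every blow-up from (a), $E(g_N)-m_0e_N$ converges to
$$(\bar k/k)\big(E(G(kz+z_0))-m_0\big).$$
The averages of this function over squares of side $L$ are $O(1/L)$.

Hence, for $\eta\in C_c(B_4\setminus D^*)$, the functions $\eta\,(E(g_N)-m_0e_N)$ satisfy the hypothesis of Lemma 2. Otherwise, blowing up at a sequence of points where it fails would give a contradiction. Also $e_N\rightharpoonup0$, by the Riemann–Lebesgue lemma in the local coordinate $\log Q$. Thus $E(g_N)\rightharpoonup0$ on $B_4\setminus D$.

Now write
$$g_N=P_N+S\big(1_{B_4\setminus D}E(g_N)\big)+S\big(1_{D_0}(E(g_N)-E(0))\big)+E(0)S1_{D_0}+S\big(1_{D_1}E(g_N)\big)$$
and take norms in $L^2(D_0)$. The first two terms tend to zero, since they are bounded in $L^4(D_0)$ and tend to zero pointwise in the interior. The third is at most $\kappa\|g_N\|_{L^2(D_0)}$. The fourth is $O(\delta^{3/2})$, by comparison with $B(x_0,\delta)$. The last is $O(\delta^3)$. ∎

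## 4. Mappings onto a reference state

Let $g$ be a phase on $\Delta$. A *$(\sigma,g)$-map* is a continuous $\varphi:O\to\Delta$ such that $F_g\circ\varphi$ is a $\sigma$-pair. Put
$$\nu=e^{i\theta\circ\varphi},\qquad a=D\varphi^T\nu,\qquad b=D\varphi^T(i\nu).$$
The components of $F_g\circ\varphi$ have gradients $e^{\rho\circ\varphi}a$ and $e^{(p-1)\rho\circ\varphi}b$. So the defining equation is
$$b=i\sigma A(a).\tag{4}$$
It is unchanged by adding an element of $\mathcal L$ to $g$, or by dilating source and target by the same factor.

The Jacobian is $J=a\wedge b=\sigma|a|^p$. Therefore, with $C$ **independent of $g$**,
$$|D\varphi|\le C(J^{1/p}+J^{1/q}),\qquad\text{and so}\qquad|D\varphi|^q\le C(1+J).\tag{5}$$

Locally $\varphi=F_g^{-1}\circ H$, with $H\in W^{1,p}\times W^{1,q}$. Mollifying $H$ gives $C^1$ approximations of $\varphi$ that converge uniformly and in $W^{1,q}$, with Jacobians converging in $L^1$. Consequently
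$$d(\varphi^*\alpha)=\varphi^*(d\alpha)\tag{6}$$
in distributions, for every smooth $1$-form $\alpha$. Likewise, for a sufficiently small rectangle $R$, a point $w_0\notin\varphi(\partial R)$, and $\eta$ supported close to $w_0$,
$$\int_R\eta(\varphi)J=\deg(\varphi,R,w_0)\int\eta.\tag{7}$$

**Lemma 6.** *A nonconstant $(\sigma,g)$-map on a bounded domain $O$ is injective if and only if*
$$\int_{\varphi^{-1}(Z)}J\le|Z|\quad\text{for all Borel sets }Z.\tag{8}$$
*If $\varphi:B\to\bar B_2$ is an injective $(\sigma,g)$-map, then $\psi=\varphi^{-1}$ is bounded in $W^{1,q}(\varphi(B))$ independently of $g$, and*
$$\int\psi\,\bar\partial\eta=\int_B\eta(\varphi)\,\bar\partial\varphi\qquad\text{for }\eta\in C_c^\infty(\varphi(B)).\tag{9}$$

*Proof.* Injectivity implies (8) by the area formula. Conversely, assume (8) and let $w_0\in\varphi(O)$. Take a small disc about $w_0$ on which $F_g=U+iV$ is bi-Lipschitz and whose closure misses some value of $\varphi$. On this disc set
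$$n=\max\big(|U-U(w_0)|,\ |V-V(w_0)|^{1/(p-1)}\big).$$
For small $s$, the image of $\{n\le s\}$ under $F_g$ is a rectangle of area $4s^p$. Fix such an $s$, and put $h_L=\min(1,L^{-1}\log^+(s/n))$, extended by zero.

Let $\mu=|a|/(n\circ\varphi)$ where $se^{-L}<n\circ\varphi<s$, and $\mu=0$ elsewhere. By (8), $\int\mu^p\le CL$. By (4) and Hölder's inequality,
$$\int_O|\nabla(h_L\circ\varphi)|\le\frac CL\int_O(\mu+\mu^{p-1})\le\frac CL(L^{1/p}+L^{1/q})\to0.$$
The functions $h_L\circ\varphi$ vanish on a fixed open set, so they tend to zero in $W^{1,1}_{loc}$. A subsequence tends to zero locally uniformly on almost every horizontal and vertical line. But these functions equal $1$ on $\varphi^{-1}(w_0)$. This fibre therefore has null projections on both axes.

Each point of the fibre thus lies inside arbitrarily small rectangles whose boundaries miss the fibre. The degree in (7) is at least one. Otherwise $J$, and hence $D\varphi$, would vanish near the point, and the fibre would have interior. By (8), the fibre is a single point and the degree is one. So $\varphi$ is injective, and (8) is an equality for $Z\subset\varphi(O)$.

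Now test (6) against the function $z$, with $\alpha=\eta\,dw$ and with $\alpha=\eta\,d\bar w$. This gives (9) and $\int\psi\,\partial\eta=-\int\eta(\varphi)\overline{\partial\varphi}$. By (5), (8) and Hölder's inequality, both right-hand sides are bounded by $C(\|\eta\|_p+\|\eta\|_q)\le C\|\eta\|_p$. ∎

**Lemma 7.** *Let phases $g_n\to g$ locally uniformly on $\Delta$, and let $\sigma_n\to\sigma$ locally in measure. Let $\varphi_n$ be injective $(\sigma_n,g_n)$-maps on a domain, which locally take values in fixed compact subsets of $\Delta$. Then a subsequence converges locally uniformly to a $(\sigma,g)$-map that is injective or constant.*

*Proof.* Normalize so that $F_{g_n}\to F_g$ in $C^1_{loc}$, and apply (T1) to $F_{g_n}\circ\varphi_n$. On compact sets the $F_{g_n}$ are uniformly bi-Lipschitz on discs of a fixed radius. Since the $\varphi_n$ are continuous, they inherit equicontinuity. The Jacobians converge in $L^1_{loc}$, so (8) passes to the limit. Apply Lemma 6 on bounded subdomains. ∎

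## 5. Mappings for both conductivities

**Proposition 8.** *Under the hypothesis of Theorem 3, for each $\delta$ and $N$ there are injective $(\sigma_j,g_N)$-maps $\varphi^j_N:B\to\bar B_2$, $j=1,2$, that agree on $B\setminus B_{1/4}$.*

*Moreover, $\varphi_N^1$ is a limit of principal maps, locally uniformly in $B$ and weakly in $W^{1,q}(B)$. These principal maps satisfy (5) on $\mathbb C$ with a constant independent of $\delta$ and $N$.*

*Proof.* Write $g_t,\theta_t,\rho_t,F_t$ for the objects associated with $g_{N,t}$.

**Step 1: a regularized problem.** For $0<\epsilon<1$ put
$$A_\epsilon(\xi)=\min\{\max\{|\xi|^{p-2},\epsilon\},1/\epsilon\}\,\xi .$$
This map is Lipschitz and strongly monotone. Hence
$$M_c\big(\tfrac12(\xi+cA_\epsilon(\xi))\big)=\tfrac12(\xi-cA_\epsilon(\xi))$$
defines a map $M_c$ of $\mathbb C$ with Lipschitz constant $k_\epsilon<1$, uniformly for $c$ between the bounds of $\sigma_1$. It fixes $0$ and commutes with conjugation.

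For a map $f$, form $a,b$ as in Section 4, with $\Theta=\theta_t\circ f$. Then
$$e^{-i\Theta}f_{\bar z}=\tfrac12(a+ib),\qquad e^{i\Theta}\overline{f_z}=\tfrac12(a-ib).$$
So the regularized equation $b=i\sigma_1A_\epsilon(a)$ in $B$ is equivalent to
$$f_{\bar z}=e^{i\Theta}M_{\sigma_1}\big(e^{i\Theta}\overline{f_z}\big)\quad\text{in }B.\tag{10}$$

Let $\mathcal X$ be the closed convex set of continuous symmetric maps $\bar B\to\bar B_2$. Given $(t,h)\in[0,1]\times\mathcal X$, put $\Theta=\theta_t\circ h$ and solve
$$\omega=1_Be^{i\Theta}M_{\sigma_1}\big(e^{i\Theta}\,\overline{(1+S\omega)}\big)$$
by contraction in $L^2$. Then $f=z+\mathcal C\omega$ is a principal map, and it is symmetric by uniqueness. By (T2), the map $(t,h)\mapsto f|_{\bar B}\in\mathcal X$ is continuous with relatively compact range.

For such a map, the Leray–Schauder–Browder theorem [Br] gives a compact connected set of fixed points $(t,f)$ that projects onto $[0,1]$. Call it $\mathcal K_\epsilon$. Its elements solve (10).

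Since $|A_\epsilon(a)|$ lies between $|a|$ and $|a|^{p-1}$, these principal maps satisfy (5) uniformly. They are therefore bounded in $W^{1,q}(B)$. Also, $S1_B=0$ in $B$ gives
$$\int_Bf_z=\pi.\tag{11}$$

**Step 2: removing the regularization.** Let $(t_n,f_n)\in\mathcal K_{\epsilon_n}$ with $\epsilon_n\to0$. We claim that a subsequence converges locally uniformly in $B$ to an injective $(\sigma_1,g_t)$-map.

We may assume that $t_n\to t$, and that $f_n\to\varphi$ a.e. and weakly in $W^{1,q}(B)$. Then $a_n\rightharpoonup a$ and $b_n\rightharpoonup b$ in $L^q$. Let $\Phi_n$ be the radial convex potential of $A_{\epsilon_n}$ with $\Phi_n(0)=0$, and let $\Phi_n^*$ be its convex conjugate. Then
$$J_n=\sigma_1\Phi_n(a_n)+\sigma_1\Phi_n^*(b_n/\sigma_1).$$
We have $\Phi_n\to|\cdot|^p/p$ and $\Phi_n^*\to|\cdot|^q/q$ locally uniformly. Apply Fenchel's inequality with bounded test fields, pass to the limit, and take the supremum over the fields. This gives
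$$\liminf\int_B\lambda_nJ_n\ge\int_B\lambda\sigma_1\Big(\frac{|a|^p}p+\frac{|b/\sigma_1|^q}q\Big)\tag{12}$$
whenever $0\le\lambda_n\to\lambda$ boundedly a.e. In particular, $a\in L^p$.

Put $H_n=F_{t_n}\circ f_n=u_n+iv_n$ and $H=F_t\circ\varphi=u+iv$. Then $u\in W^{1,p}$ and $v\in W^{1,q}$. For $0\le\zeta\in C_c^\infty(B)$,
$$\int\zeta\,\nabla u_n\wedge\nabla v_n=-\int u_n\nabla\zeta\wedge\nabla v_n\longrightarrow\int\zeta\,\nabla u\wedge\nabla v.$$
So for $\lambda_n=\zeta\exp(p\,\rho_{t_n}\circ f_n)$, the left side of (12) equals $\int\lambda\,a\wedge b$. This forces equality in Young's inequality, which means $b=i\sigma_1A(a)$. Thus $H$ is a $\sigma_1$-pair, and in particular it is continuous.

Given $x\in B$, choose $r$ so that $H$ has small oscillation on $B(x,2r)$. By Lemma 1(a), every subsequence of $H_n$ has a further subsequence converging uniformly on some $\partial B(x,s)$ with $r<s<2r$. The $F_t$ are uniformly locally bi-Lipschitz, so $f_n$ then has small oscillation on that circle. By (T3), it has small oscillation on $B(x,r)$. Hence the $f_n$ are equicontinuous and converge locally uniformly.

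Taking $\lambda_n=\eta(f_n)$ in (12), with $0\le\eta\in C_c(\mathbb C)$, gives (8). By (11), $\varphi$ is nonconstant. Lemma 6 now proves the claim.

It follows that a subsequence of the sets $\mathcal K_{1/n}$ has a Hausdorff limit $\mathcal K$ in $[0,1]\times C(B)$, where $C(B)$ carries the topology of locally uniform convergence. The set $\mathcal K$ is connected and projects onto $[0,1]$. For each $(t,\varphi)\in\mathcal K$, the map $\varphi$ is a symmetric injective $(\sigma_1,g_t)$-map and a limit of principal maps as stated.

**Step 3: transfer to $\sigma_2$.** Call $(t,\varphi)\in\mathcal K$ *good* if there is a continuous $\tilde\varphi:B\to B_4$ with
$$F_t\circ\tilde\varphi=T(F_t\circ\varphi),\qquad\tilde\varphi=\varphi\ \text{ on }B\setminus B_{1/4}.$$
Such a $\tilde\varphi$ is a $(\sigma_2,g_t)$-map. The form $\tilde\varphi^*\alpha-\varphi^*\alpha$ has compact support, so (6) gives
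$$\int\eta(\tilde\varphi)J_{\tilde\varphi}=\int\eta(\varphi)J_\varphi\qquad\text{for }\eta\in C_c^\infty(\mathbb C).$$
By Lemma 6, $\tilde\varphi$ is injective. By (T3), its image lies in $\bar B_2$.

Elements with $t=0$ are good. Indeed $F_0=\mathrm{id}$, and $|T\varphi|\le2\sqrt2$ by the maximum principle.

The good set is closed, by Lemma 7 and the continuity of $T$.

It is also open. Choose $r_0,r_1>0$ such that, for all $t$ and all $w\in\bar B_2$, the map $F_t$ is injective on $B(w,r_0)\subset B_4$ and its image contains $B(F_t(w),r_1)$. If $(t',\varphi')\in\mathcal K$ is close to a good $(t,\varphi)$, then on $\bar B_{1/2}$
$$|T(F_{t'}\circ\varphi')-F_{t'}\circ\tilde\varphi|<r_1,\qquad|\varphi'-\varphi|<r_0.$$
For $x\in\bar B_{1/2}$, let $\tilde\varphi'(x)$ be the unique $F_{t'}$-preimage of $T(F_{t'}\circ\varphi')(x)$ in $B(\tilde\varphi(x),r_0)$. This map is continuous, and it equals $\varphi'$ for $|x|\ge1/4$. Extend it by $\varphi'$.

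By connectedness, every element of $\mathcal K$ is good. Take one with $t=1$. ∎

## 6. Oscillation forces conformality

**Proposition 9.** *Fix $\delta$ and a conductivity $\sigma$. Let $\varphi_N:B\to\bar B_2$ be injective $(\sigma,g_N)$-maps. Then*
$$\int_B\eta(\varphi_N)\,\bar\partial\varphi_N\to0\qquad\text{for every }\eta\in C_c(\mathbb C\setminus D^*).$$

*Proof.* By (5) and (8), $f_N=1_B\,\eta(\varphi_N)\bar\partial\varphi_N$ is bounded in $L^q$. We verify the hypothesis of Lemma 2. Fix $\epsilon>0$.

By Egorov's theorem there is a compact $K\subset B$ with $|B\setminus K|<\epsilon/2$ such that $(|\sigma-\sigma(x)|)_{B(x,r)}\to0$ as $r\to0$, uniformly for $x\in K$. Choose $M$ so that, for every $N$, the maximal function of $1_B|D\varphi_N|$ exceeds $M$ on a set of measure less than $\epsilon/2$.

Suppose the hypothesis of Lemma 2 fails along a subsequence. Then there are $x_N\in K$, at which the maximal function is at most $M$, such that $w_N=\varphi_N(x_N)\in\operatorname{supp}\eta$ and $x_N$ lies in no square of the required kind.

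Applying (T3) on circles of radius between $r$ and $2r$ gives
$$\operatorname*{osc}_{B(x_N,r)}\varphi_N\le\frac1r\int_{B(x_N,2r)}|D\varphi_N|\le4\pi Mr\qquad\text{if }2r<\operatorname{dist}(K,\partial B).$$
With $\ell_N$ as in Lemma 5, put
$$\tilde\varphi_N(z)=\frac{\varphi_N(x_N+\ell_Nz)-w_N}{\ell_N}.$$
Along a subsequence, $\sigma(x_N+\ell_Nz)$ converges locally in measure to a constant $c$, and the rescaled phases converge as in Lemma 5(a). By Lemma 7, a further subsequence of $\tilde\varphi_N$ converges locally uniformly on $\mathbb C$ to a map $\varphi_\infty$ of at most linear growth. This map is constant or injective, and $\Pi\circ G(k\varphi_\infty+z_0)$ is a $c$-pair.

By Lemma 4, $\varphi_\infty=k'z+O(1)$, where $k'=0$ in the constant case. Green's formula expresses $(\bar\partial\tilde\varphi_N)_R$ as a boundary integral. Hence
$$\limsup_N\ \sup_R|(\bar\partial\tilde\varphi_N)_R|\le C/L,$$
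where $R$ ranges over squares containing $0$ with side in $[L,2L]$, and $C$ is independent of $L$.

Let $R_N\ni x_N$ be a dyadic square with side in $[L\ell_N,2L\ell_N]$. On $R_N$, the oscillation of $\eta(\varphi_N)$ tends to zero, and $(|D\varphi_N|)_{R_N}\le CM$. So $\limsup|(f_N)_{R_N}|\le C\|\eta\|_\infty/L$, while $\operatorname{diam}R_N\to0$. For large $L$ this contradicts the choice of $x_N$. ∎

## 7. Proof of Theorem 3

### Step 1: the limit $N\to\infty$

Fix a small $\delta$. By Propositions 8 and 9 and a diagonal choice over countably many $\eta$, there are principal maps $f_N$, satisfying (5) uniformly, such that
$$f_N-\varphi_N^1\to0\ \text{ locally uniformly in }B,\qquad\int\eta(f_N)\bar\partial f_N\to0\ \text{ for all }\eta\in C_c(\mathbb C\setminus D^*).$$
The inverses also satisfy (5), because $|Df^{-1}|\circ f=|Df|/J_f$. So they are bounded in $W^{1,q}_{loc}$, and along a subsequence $f_N^{-1}\to\psi_\delta$ in $L^1_{loc}$.

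Identity (9) holds for quasiconformal maps by change of variables. Hence $\psi_\delta$ is holomorphic off $D^*$. Since $|\psi_\delta-w|\le3$, the isolated point of $D^*$ is removable. By Lemma 1(b) and (T3), the convergence is locally uniform on $\mathbb C\setminus D$, and $\psi_\delta=w+O(1/w)$ is injective there.

We claim that, with $C$ independent of $\delta$,
$$|\psi_\delta(w)-w|\le\frac{C\delta^2}{\operatorname{dist}(w,\{x_0,x_1\})}\quad\text{when this distance is at least }4\delta.\tag{13}$$
Expand $\psi_\delta=\sum a_n(w-x_0)^n$ on $2\delta\le|w-x_0|\le d/2$. Cauchy's estimate gives $|a_n|\le C(2/d)^n$ for $n\ge1$. The image of the circle of radius $2\delta$ is positively oriented, because $\psi_\delta$ is a limit of orientation-preserving homeomorphisms of $\mathbb C$. Its enclosed area is therefore
$$\pi\sum_nn|a_n|^2(2\delta)^{2n}\ge0.$$
It follows that $|a_{-n}|\le C\delta(2\delta)^n$ for $n\geq1$. The same holds at $x_1$. By Liouville's theorem, $\psi_\delta-w$ is the sum of the two principal parts, which proves (13).

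Applying (T3) to $f_N^{-1}$ also gives
$$|\psi_\delta-x_0|\le C\delta\quad\text{on }B(x_0,4\delta)\setminus D.\tag{14}$$

By (13) and (T3), for small $\delta$ the maps $\varphi_N^1=\varphi_N^2$ converge uniformly on $\{1/3\le|z|\le3/4\}$ to $\psi_\delta^{-1}$, which is close to the identity there. So for large $N$, both inverses $\psi_N^j=(\varphi_N^j)^{-1}$ are defined on $B_{2/3}$. They converge to $\psi_\delta$ on $\{1/2<|w|<2/3\}$.

By Lemma 6 and Proposition 9, the $\psi_N^j$ are bounded in $W^{1,q}(B_{2/3})$, and each of their subsequential limits is holomorphic on $B_{2/3}\setminus D$. This set is connected, so every such limit equals $\psi_\delta$ there. Lemma 1(b) gives
$$\psi^j_N\to\psi_\delta\quad\text{locally uniformly in }B_{2/3}\setminus D,\qquad j=1,2.\tag{15}$$

### Step 2: the limit $\delta\to0$

By (13) and (14), along some sequence $\delta_n\to0$ the maps $(\psi_{\delta_n}(x_0+\delta_nw)-x_0)/\delta_n$ converge locally uniformly on $\{|w|>1\}$. The limit is a conformal map $\Psi=w+O(1/w)$. Let
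$$K=\mathbb C\setminus\Psi(\{|w|>1\}),$$
which is compact.

For $\delta=\delta_n$ and a large $N=N_n$, put
$$\hat\varphi^j_n(z)=\frac{\varphi^j_{N}(x_0+\delta_nz)-x_0}{\delta_n},\qquad\hat g_n(w)=g_{N}(x_0+\delta_nw).$$
By (15), Lemma 5(b) and (T2), we can choose $N_n$ so that, locally uniformly,
$$(\hat\varphi_n^j)^{-1}\to\Psi\ \text{ on }\{|w|>1\},\qquad\hat g_n\to0\ \text{ on }B.$$
The conductivities $\sigma_j(x_0+\delta_nz)$ converge locally in measure to $c_j=\sigma_j(x_0)$.

By (T3), $\hat\varphi_n^j\to\Psi^{-1}$ off $K$, and these maps are locally bounded on $\mathbb C$. By (5) and (8), a subsequence converges a.e. and weakly in $W^{1,q}_{loc}$ to a map $\varphi^j=X^j+iY^j$, which equals $\Psi^{-1}$ off $K$.

We claim that
$$\nabla Y^j=ic_jA(\nabla X^j)\quad\text{a.e. on }K.\tag{16}$$
There are three cases.

* If $\hat\varphi^j_n(x)\to w$ with $|w|>1$, then $x=\Psi(w)\notin K$. So $|\varphi^j|\le1$ a.e. on $K$.
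* Let $Z\subset K\cap\{|\varphi^j|=1\}$ be a set on which the convergence is uniform. By (8), $\int_ZJ_{\hat\varphi_n^j}\to0$, and then (5) gives $\int_Z|D\hat\varphi_n^j|\to0$. By Egorov's theorem, $D\varphi^j=0$ a.e. on $K\cap\{|\varphi^j|=1\}$.
* By Lemma 1(b), almost every $x$ with $|\varphi^j(x)|<1$ lies in a disc that $\hat\varphi_n^j$ maps into a fixed compact subset of $B$ for all large $n$. Lemma 7, with limiting phase $0$, shows that $\varphi^j$ is a $c_j$-pair on that disc.

This proves (16). Since $\nabla Y^j\in L^q(K)$, it also shows that $\nabla X^j\in L^p(K)$.

### Step 3: identification

The function $X^1-X^2$ vanishes off $K$, so it lies in $W^{1,p}(\mathbb C)$ and has compact support. Hence $\int\nabla(X^1-X^2)\wedge\nabla Y^j=0$. By (16),
$$\int_KA(\nabla X^j)\cdot\nabla(X^1-X^2)=0,\qquad j=1,2.$$
Subtract these identities. Strict monotonicity of $A$ gives $X^1=X^2=:X$.

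Suppose that $c_1\ne c_2$, and define
$$\Xi=X+i\,\frac{c_1Y^2-c_2Y^1}{c_1-c_2}.$$
Off $K$ we have $\Xi=\Psi^{-1}$. Its derivative is square integrable on bounded subsets of $\mathbb C\setminus K$, because their images have finite area. On $K$, (16) gives $\nabla\operatorname{Im}\Xi=0$ a.e., while $\nabla X\in L^p(K)\subset L^2(K)$. Thus $\Xi\in W^{1,2}_{loc}(\mathbb C)$.

Let $O$ be the Jordan domain bounded by $\Psi(\partial B_2)$. Stokes' theorem gives $\int_OJ_\Xi=|B_2|=4\pi$. But $J_\Xi=0$ a.e. on $K$, so
$$\int_OJ_\Xi=\int_{O\setminus K}|(\Psi^{-1})'|^2=|B_2\setminus B|=3\pi.$$
This contradiction shows that $\sigma_1(x_0)=\sigma_2(x_0)$. Almost every point of $B_{1/4}$ is an admissible choice of $x_0$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
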